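# Model Selection and Inference in High Dimensional Linear Regression with Arbitrarily Collinear Regressors

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper considers a linear regression with $T$ observations, $n$ candidate regressors and at most $k$ signals, where $k$ is fixed. Dependence among the candidates is unrestricted, and their covariance matrix may be singular. We construct a multiple testing selection rule and a confidence interval whose running time is polynomial in $n$ and $T$, with an exponent that does not depend on $k$. For every bounded design, the probability of selecting any proxy or noise variable tends to zero, and the interval has asymptotic coverage at least equal to its nominal level. If the regressor of interest has an idiosyncratic component with variance $\nu^2$, the interval is asymptotically no longer than the classical interval with standard error $\sigma/(\nu\sqrt T)$. If each signal has such a component, the true model is recovered at the sharp threshold $\sqrt{2\log n}$. No eigenvalue, irrepresentable or dominance condition is used, and no regressor needs to be a sparse function of the others.

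## 1 Introduction

Large economic data sets contain many variables that measure nearly the same thing. A researcher who regresses an outcome on them wants to know which variables matter, and by how much, without first having to rule out near dependencies among the rest.

Kapetanios, Sarafidis and Ventouri (2026) address this problem by Boosting with Multiple Testing (BMT), a forward selection rule with a Bonferroni type threshold. They prove exact recovery under local eigenvalue bounds and a dominance condition, by which some signal outscores every proxy at every stage. Their retesting variants avoid dominance but require a fixed number of proxies. The threshold exponent must exceed an unspecified constant, and inference after selection is pointwise.

Design conditions also underlie most methods of uniform inference. The debiased Lasso (Zhang and Zhang, 2014; van de Geer et al., 2014; Javanmard and Montanari, 2014) and double selection (Belloni et al., 2014) rely on compatibility or eigenvalue conditions. The known ways around these conditions each have a cost. Law and Ritov (2021) use exponential weighting, whose exact evaluation is a sum over subsets of regressors. Bradic et al. (2022) require a sparse row of the precision matrix. Meinshausen (2015) gives bounds that are valid on any design and are aimed mainly at groups of coefficients. Armstrong et al. (2020) obtain validity on any design from an $\ell_1$ bound on the coefficients, and show that a fixed bound of this kind lengthens the interval by a factor of order $\sqrt{\log n}$.

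This leaves a basic question. With a fixed number of signals, can one obtain error control on every design, together with classical precision, without examining of order $n^k$ models? We show that one can, and establish three results.

First, a rule that uses the ordinary Bonferroni threshold excludes all proxies and noise variables with probability tending to one, whatever the dependence among the regressors. It finds every signal whose standardised idiosyncratic contribution exceeds $\sqrt{2\log n}$ by a fixed factor. The constant cannot be reduced.

Second, we give a confidence interval for one coefficient that is valid uniformly over designs and sparse coefficient vectors. Its length matches that of least squares on all candidates in the classical setting where $T$ is much larger than $n$. The controls may be exactly collinear, and their coefficients need not be identified.

Third, both results rest on a deterministic inequality. From any design one can compute $O(n^2)$ subspaces of small dimension such that a vector nearly orthogonal to these subspaces is nearly orthogonal to every $k$ sparse fit.

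Several ideas are borrowed. The choice of a score vector by convex programming follows Javanmard and Montanari (2014). Kelner et al. (2023) proposed enlarging the candidate set until every sparse fit is correlated with one of its members, and asked how large the enlarged set must be. Our balancing step is related to the transformation of Forster (2002). The random walk argument is in the spirit of Lovász and Simonovits (1990) and Arora et al. (2010). Alternating between the removal of dense parts and hashing recalls Andoni and Razenshteyn (2015).

Section 2 describes the procedures, Section 3 states the results, and Section 4 concludes. All proofs are in the Appendix.

**Notation.** $\|\cdot\|$ is the Euclidean norm and $\circ$ is the entrywise product. $P_U$ projects on the subspace $U$, and $M_f$ projects off the vector $f$, with $M_0=I$. For a set of rows $\mathcal T$, $x^{\mathcal T}$ is $x$ with all other entries set to zero. Put $N=nT$ and $\ell=\log\log N$. Constants $C_k$ depend only on $k$ and may change between occurrences. Running times count operations on real numbers.

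## 2 Setup

The data generating process is
$$
y_t=\sum_{i=1}^n\beta_i x_{it}+u_t,\qquad t=1,\dots,T. \tag{1}
$$
The columns of $X$ are $x_1,\dots,x_n$. The signal set $S=\{i:\beta_i\ne0\}$ has at most $k$ elements, and the bound $k$ is known. Preselected controls, such as an intercept, are listed among the candidates and counted in $k$.

Fix $\delta\in(0,1/2)$ and set
$$
\rho=T^{-\delta/4},\qquad \eta=T^{-1/2+\delta/4},\qquad J=\lceil(\log T)^2\rceil,\qquad \varepsilon=(\log n)^{-1/4}.
$$

Both procedures call a *score routine*. Its inputs are an index $j$, a trial value $b$ and a set of rows $\mathcal T_1$. Write $y^b=y-bx_j$. For $f$ supported on $\mathcal T$, let $\mathcal U(\mathcal T,f)$ be the family of subspaces that Theorem 3 below computes from the columns $M_fx_i^{\mathcal T}$, $i\ne j$. We call these subspaces *blocks*. They are supported on $\mathcal T$ and orthogonal to $f$.

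The routine starts with $J$ boosting stages, each of which admits one block. Set $f_1=0$. At stage $l$:

1. Draw $I_l\subseteq\mathcal T_l$ by including each row independently with probability $\rho$, and put $\tilde y_l=(y^b)^{I_l}/\rho$.
2. Choose $\widehat U\in\mathcal U(\mathcal T_l,f_l)$ to maximise $\|P_U\tilde y_l\|$.
3. Set $\mathcal T_{l+1}=\mathcal T_l\setminus I_l$. Project $\tilde y_l$ on $\operatorname{span}(f_l)\oplus\widehat U$, and let $f_{l+1}$ be the restriction of this projection to $\mathcal T_{l+1}$.

Now write $\mathcal T=\mathcal T_{J+1}$ and $f=f_{J+1}$. The score vector $z$ solves the convex program
$$
\max_z\ z'x_j\quad\text{subject to}\quad z=z^{\mathcal T},\quad z'f=0,\quad \|z\|\le1,\quad \|z\|_\infty\le\eta,\quad \max_{U\in\mathcal U(\mathcal T,f)}\|P_Uz\|\le\eta. \tag{2}
$$
Any feasible point whose value is within $\|x_j\|/T$ of the maximum will do. The routine returns
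$$
Z=z'y^b,\qquad D=z'x_j,\qquad W=\varepsilon+\|z\circ(y^b-f)\|.
$$
If $\|x_i\|>T$ for some $i\neq j$, it returns $(Z,D,W)=(0,0,1)$.

**Selection.** For each $j$, run the routine on all rows with $b=0$. For a fixed $\alpha\in(0,1)$, select
$$
\widehat S=\{j:|Z_j|>q_nW_j\},\qquad q_n=\Phi^{-1}\{1-\alpha/(2n)\}.
$$
This is the first stage BMT threshold with exponent one.

**Interval for $\beta_j$.** Run the routine with $b=0$ on the first $\lceil T/\log T\rceil$ rows, obtaining $(Z_0,D_0,W_0)$. If $D_0<T^{3\delta/4}$, report $\mathcal I_j=\mathbb R$. Otherwise run it on the remaining rows with $b=\tilde b=Z_0/D_0$, and report
$$
\mathcal I_j=\Big[\tilde b+\frac{Z-qW}{D},\ \tilde b+\frac{Z+qW}{D}\Big],\qquad q=\Phi^{-1}(1-\alpha/2).
$$
If $D\le0$, report $\mathcal I_j=\mathbb R$ instead.

## 3 Theoretical Results

### 3.1 Assumptions

The design, coefficients and error distributions may all change with $T$. The conclusions are therefore uniform over classes of models that satisfy the following assumptions with common bounds.

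**Assumption 1.** The bound $k$ is fixed. For some $1\le B=T^{o(1)}$, $\|\beta\|_1\le B$ and $\Pr(\max_{i,t}|x_{it}|\le B)\to1$.

**Assumption 2.** The errors have the form $u_t=g_t(x_{1t},\dots,x_{nt},\xi_t)$, where the $\xi_t$ are independent of each other and of $X$. Given $X$, each $u_t$ has mean zero, variance at most a constant $\sigma^2>0$, and sub-Gaussian norm bounded by a constant.

**Assumption 3.** $n,T\to\infty$ and $(\log\log nT)^k=o(\log T)$.

Assumption 1 allows fixed designs, and random designs with sub-Weibull tails and any dependence across variables and time. The procedures do not use $B$. Assumption 2 allows heteroskedasticity but imposes strict exogeneity. Assumption 3 holds if $n=O(T^\kappa)$, and even if $n=\exp\{(\log T)^\kappa\}$, for any fixed $\kappa$.

These three assumptions suffice for error control. Power requires that the regressor being tested has some variation of its own.

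**Assumption 4$(j)$.** We have $x_j=\bar x_j+\nu_j\zeta_j$ for a number $\nu_j\ge T^{-1/2+\delta}$. The entries of $\zeta_j$ are independent, with mean zero, variance one and bounded sub-Gaussian norm. The vector $\zeta_j$ is independent of $(\bar x_j,(x_i)_{i\ne j},(\xi_t)_t)$.

Neither $\bar x_j$ nor $\nu_j$ needs to be known, and $\bar x_j$ may be a dense or nonlinear function of the other candidates. For independent and identically distributed Gaussian rows, one can take $\nu_j^2$ to be the variance of $x_{jt}$ conditional on all other candidates. Nothing is assumed about how those other candidates relate to each other.

### 3.2 True model recovery

**Theorem 1.** Suppose that Assumptions 1–3 hold.

(a) $\Pr(\widehat S\subseteq S)\to1$.

(b) Suppose also that, for some fixed $\gamma>0$, every $j\in S$ satisfies Assumption 4$(j)$ and
$$
\sqrt T\,\nu_j|\beta_j|/\sigma\ge(1+\gamma)\sqrt{2\log n}. \tag{3}
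$$
Then $\Pr(\widehat S=S)\to1$.

(c) $\widehat S$ is computed in at most $C_kN^{C_0}$ operations, where $C_0$ is an absolute constant.

Part (a) needs no lower bound on the coefficients. If $X\beta$ has several sparse representations satisfying Assumption 1, it applies to each of them.

The factor $1+\gamma$ in (3) cannot be replaced by $1-\gamma$. Take independent standard normal regressors, normal errors, and one signal in a uniformly random position with coefficient $(1-\gamma)\sigma\sqrt{2\log n/T}$, where $0<\gamma<1$. The mutual information between the position and the data is at most $(1-\gamma)^2\log n$. By Fano's inequality, every procedure then succeeds with probability at most $(1-\gamma)^2+o(1)$.

### 3.3 Uniform inference

**Theorem 2.** Suppose that Assumptions 1–3 hold, and let $j$ be any index.

(a) $\liminf\Pr(\beta_j\in\mathcal I_j)\ge1-\alpha$.

(b) Under Assumption 4$(j)$, the length of $\mathcal I_j$ is at most $\{2q+o_p(1)\}\,\sigma/(\nu_j\sqrt T)$.

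(c) $\mathcal I_j$ is computed in at most $C_kN^{C_0}$ operations.

With homoskedastic errors and a fixed nonsingular Gaussian design, $\sigma/(\nu_j\sqrt T)$ is the asymptotic standard error of least squares on all candidates. Theorem 2 attains it when that regression cannot be run. Only the regressor of interest has to satisfy Assumption 4.

### 3.4 Construction of the blocks

**Theorem 3.** Fix $k$, let $N$ be sufficiently large, and let $x_1,\dots,x_n\in\mathbb R^T$ satisfy $\|x_i\|\le T$. In at most $C_kN^{C_0}$ operations one can compute a family $\mathcal U$ of at most $C_kn^2$ subspaces of the column space of $X$, each of dimension at most $K=\exp(C_k\ell^k)$, with the following property. For every $z\in\mathbb R^T$ and every $\gamma\in\mathbb R^n$ with at most $k$ nonzero entries,
$$
|z'X\gamma|\le2^k\big(\|X\gamma\|+T^{-1/2}\|\gamma\|\big)\max_{U\in\mathcal U}\|P_Uz\|. \tag{4}
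$$

Under Assumption 3, $K=T^{o(1)}$. The leading term in (4) is the size of the fit $X\gamma$, which under collinearity can be far smaller than the sizes of its individual terms.

The inequality is used twice. With $z$ equal to the current residual, it shows that some block makes progress. With $z$ equal to the score vector, it bounds the bias.

### 3.5 Comparison with other methods

Kapetanios et al. (2026) give an example in which their dominance condition fails. There are three signals $(f_t+e_{st})/\sqrt2$ with unit coefficients, and a proxy $(7f_t+e_{pt})/\sqrt{50}$. With independent standard normal components, each signal satisfies Assumption 4 with $\nu_j^2=1/2$. Theorem 1 therefore gives exact recovery. It continues to do so after adding any polynomial number of such proxies, including exact duplicates and bounded linear combinations of them.

The debiased Lasso bounds its bias by the $\ell_1$ error of the coefficient estimate times a factor of order $\sqrt{\log n}$. Under collinearity that error need not vanish. Inequality (4) replaces it with a prediction error, which can be made small on every design.

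On the computational side, Chandrasekaran et al. (2025) treat prediction on arbitrary designs when the support is drawn at random. Theorem 3 holds for every support. The hardness results of Zhang et al. (2014) and Lin et al. (2026) concern sparse outputs and growing $k$. They do not conflict with our results, since here $k$ is fixed and the fit $f$ is dense.

## 4 Concluding Remarks

With a fixed number of signals, error control and classical precision require neither a well conditioned design nor exhaustive search. The only condition on dependence concerns the variable being tested, and it is needed only for power.

The results have three limitations. The constants grow very quickly with $k$, so the procedures establish what is possible and are not proposed as practical replacements for BMT. Assumption 2 excludes lagged dependent variables, which the theory of BMT allows. Finally, Assumption 3 requires $T$ to grow faster than every fixed power of $\log n$. We have not been able to reduce $K$ in Theorem 3 to a power of $\log N$.

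## Appendix A: Theoretical Derivations

### A.1 Technical lemmas

Throughout, $N$ is sufficiently large in terms of $k$, and "polynomial time" means at most $C_kN^{O(1)}$ operations with an absolute exponent. Put
$$
\theta=2^{-k-1},\qquad \tau=2^{-k}/6,\qquad p=\lceil8\ell/\tau\rceil.
$$
For $w\ge1$ define
$$
\lambda=\frac{\theta^2}{4w},\qquad L_0=\Big\lceil\frac{8p}{\tau}\log\frac1\lambda\Big\rceil,\qquad \Gamma(w)=e^{3L_0}.
$$
Then $\lambda\le1/64$ and $\log\Gamma(w)\le C_k\ell\log(2w)$.

#### A.1.1 Covering correlated pairs

If correlations are small on average, the strongly correlated pairs can be covered by small clusters, with each vertex in few of them.

**Lemma 1.** Let $V$ be a set of at most $kn$ vertices with positive probability weights $\omega$. Let $\kappa$ be a positive semidefinite matrix on $V$ with entries in $[0,w]$, such that
$$
\sum_{a'}\omega(a')\kappa(a,a')\le2w/\Gamma(w)\qquad\text{for all }a.
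$$
In polynomial time one can find clusters $Q\subseteq V$, each with an integer level $L\ge L_0$, such that:

(i) a cluster of level $L$ has $\omega(Q)\le e^{-L}$;

(ii) any distinct $a,a'$ with $\kappa(a,a')>\theta^2$ lie in a common cluster;

(iii) each vertex lies in at most $e^{2\tau L}$ clusters of level $L$.

*Proof.* Let $F$ be any nonempty set of pairs as in (ii), viewed as a graph with degrees $d(a)$. We claim that one can find $L\ge L_0$ and a nonempty $Q$ with $\omega(Q)\le e^{-L}$, in which every vertex $a$ has at least $e^{-\tau L}d(a)/16>0$ neighbours.

Given the claim, start with all such pairs, extract $Q$, delete the edges inside it, and repeat until no edge remains. Membership of a cluster of level $L$ multiplies the degree of a vertex by at most $1-e^{-\tau L}/16$. This can happen at most $1+16e^{\tau L}\log|V|\le e^{2\tau L}$ times. It remains to prove the claim.

*Step 1: a regular subgraph.* Successively delete vertices whose current degree is below $\{d(a)+2|F|\omega(a)\}/8$. Fewer than $|F|/2$ edges are lost. Call the remaining graph $F'$, its degrees $d'$, and its random walk matrix $P$. The stationary distribution is $\pi=d'/(2|F'|)$. On the remaining vertices, $d'\ge d/8$ and $\pi\ge\omega/8$.

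For a set $Q$ of remaining vertices, let $e(Q)$ be the fraction of edges of $F'$ inside $Q$. Thus $e(Q)=\langle1_Q,P1_Q\rangle_\pi$. Call $(Q,L)$ *good* if $Q\ne\varnothing$, $L\ge L_0$, $\omega(Q)\le e^{-L}$ and $e(Q)\ge e^{-\tau L}\pi(Q)$.

From a good $Q$, successively delete vertices with fewer than $e^{-\tau L}d'(a)/2$ neighbours in the current set. Fewer than $e^{-\tau L}\pi(Q)|F'|\le e(Q)|F'|$ edges are lost. The remaining set is therefore nonempty and satisfies the claim. So it suffices to find a good pair.

*Step 2: the walk retains correlation.* Let $V_0=\{a:\pi(a)>e^{L_0}\omega(a)\}$, so that $\omega(V_0)\le e^{-L_0}$. If $e(V_0)\ge1/2$, then $(V_0,L_0)$ is good. Otherwise a random directed edge starts outside $V_0$ with probability at least $1/4$.

Write $\kappa(a,a')=\langle\psi(a),\psi(a')\rangle$ and $\psi_0=\psi1_{V_0^c}$. In the vector valued space $L^2(\pi)$,
$$
\langle P\psi_0,\psi\rangle\ge\theta^2/4=\lambda w,\qquad \|\psi_0\|^2\le\|\psi\|^2\le w.
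$$
Hence $\|P\psi_0\|^2\ge\lambda^2w$. Jensen's inequality for the spectral measure of $P^2$ gives $\langle\psi_0,P^{2p}\psi_0\rangle\ge w\lambda^{2p}$. Some vertex $a_0$ therefore satisfies
$$
\sum_{a\notin V_0}P^{2p}(a_0,a)\kappa(a_0,a)\ge w\lambda^{2p}. \tag{A.1}
$$

*Step 3: without a good pair, the walk spreads out.* Define
$$
L^{(0)}=\max\{L_0,\lceil2\log|V|\rceil\},\qquad L^{(i+1)}=\max\{L_0,\lceil(1-\tau/4)L^{(i)}\rceil\},\qquad h_i=16e^{L^{(i)}}.
$$
Since $L_0\ge8/\tau$, we have $L^{(i+1)}\le\max\{L_0,(1-\tau/8)L^{(i)}\}$. The choice of $p$ then gives $L^{(2p)}=L_0$.

Set $g_0=1_{a_0}/\pi(a_0)$ and $g_{i+1}=\min(Pg_i,h_{i+1})$. Then $g_i\le h_i$ and $\int g_i\,d\pi\le1$. Let
$$
Q_i=\{g_i>h_{i+1}\}\cup\{Pg_i>h_{i+1}\}.
$$
By Markov's inequality $\pi(Q_i)\le2/h_{i+1}$, so $\omega(Q_i)\le e^{-L^{(i+1)}}$.

Suppose that none of the pairs $(Q_i,L^{(i+1)})$, $i<2p$, is good. Since $g_i\le h_{i+1}+h_i1_{Q_i}$, the mass removed at step $i$ is
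$$
\int(Pg_i-h_{i+1})_+\,d\pi\le h_i\,e(Q_i)\le2\exp\{L^{(i)}-(1+\tau)L^{(i+1)}\}\le2e^{-\tau L_0/2}.
$$
The last inequality uses $L^{(i)}-L^{(i+1)}\le\tau L^{(i+1)}/2$.

The distribution $P^{2p}(a_0,\cdot)$ has density $P^{2p}g_0\ge g_{2p}$ with respect to $\pi$, and the difference integrates to the total removed mass. Also $g_{2p}\le16e^{L_0}$, and $\pi\le e^{L_0}\omega$ outside $V_0$. The left side of (A.1) is therefore at most
$$
4pw\,e^{-\tau L_0/2}+32w\,e^{2L_0}/\Gamma(w)\le(4p+32)w\lambda^{4p}<w\lambda^{2p}.
$$
This contradicts (A.1). Trying every starting vertex and every $i<2p$ thus finds a good pair. ∎

#### A.1.2 Nested partitions and balancing

Let $[k]=\{1,\dots,k\}$ index the positions in a sparse combination. The letters $A,A',E$ denote nonempty subsets of $[k]$. An *item* is a pair $(r,i)\in[k]\times[n]$, and $\Omega_A=A\times[n]$.

A *system* consists of a partition $\mathcal P_A$ of $\Omega_A$ for each $A$, subject to two conditions:

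- If $|A|=1$, the cells of $\mathcal P_A$ are single items.
- If $A\subset E$, each cell of $\mathcal P_A$ is contained in a cell of $\mathcal P_E$.

Cells of different partitions are treated as distinct objects. Write $A(a)$ for the cell of $\mathcal P_A$ containing the item $a$, and $E(c)$ for the cell of $\mathcal P_E$ containing the cell $c$.

Each cell $c$ carries a positive semidefinite $T\times T$ matrix $H_c$. For the cell $\{(r,i)\}$ of $\mathcal P_{\{r\}}$, it is always $Tx_ix_i'$. For $c\in\mathcal P_A$ define
$$
G_c^+=I+\sum_{E\supsetneq A}H_{E(c)},\qquad G_c=G_c^++H_c,\qquad \Pi_c=(G_c^+)^{-1}-G_c^{-1}.
$$
Then $\operatorname{rank}\Pi_c\le\operatorname{rank}H_c$. If $A\subsetneq E$ and $d=E(c)$, then
$$
0\preceq\Pi_c\preceq(G_c^+)^{-1}\preceq G_d^{-1}. \tag{A.2}
$$

Set $w_1=\lceil\log(1+T^3)\rceil$. For $2\le m\le k$, set $\Gamma_m=\Gamma(w_{m-1})$ and $w_m=2^{k+1}\Gamma_mw_{m-1}$. By induction $\log w_m\le C_k\ell^m$. In particular $w_k\le K\le N$.

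**Lemma 2.** For any system, one can compute in polynomial time matrices $H_c$ such that $\operatorname{rank}H_c\le w_{|A|}$ for $c\in\mathcal P_A$, and
$$
\sum_{a\in d\cap\Omega_A}\Pi_{A(a)}\preceq\frac{|d|}{\Gamma_{|E|}}G_d^{-1}\qquad\text{for all }A\subsetneq E\text{ and }d\in\mathcal P_E. \tag{A.3}
$$

*Proof.* Start with $H_d=0$ whenever $d\in\mathcal P_E$ and $|E|\ge2$. If (A.3) fails, choose $h$ with
$$
h'G_d^{-1}h=1,\qquad \sum_{a\in d\cap\Omega_A}h'\Pi_{A(a)}h>|d|/\Gamma_{|E|},
$$
and add $hh'$ to $H_d$. Repeat until (A.3) holds.

To count the updates, let $\varphi_c=\log\det G_c-\log\det G_c^+\ge0$. The update raises $\varphi_d$ by $\log2$. If $c\in\mathcal P_{A'}$, $A'\subsetneq E$ and $E(c)=d$, it changes $\varphi_c$ by
$$
\log\frac{1+h'G_c^{-1}h}{1+h'(G_c^+)^{-1}h}\le-\tfrac12h'\Pi_ch,
$$
where (A.2) was used. No other $\varphi_c$ changes.

We show by induction on $m$ that, for a cell of $\mathcal P_E$ with $|E|=m$, the initial value of $\varphi$ plus all its increases is at most $w_m$. For $m=1$ there are no increases, and the initial value is at most $\log(1+T^3)$.

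For $m\ge2$ and $d\in\mathcal P_E$, consider the nonnegative quantity
$$
\sum_{A\subsetneq E}\ \sum_{a\in d\cap\Omega_A}\varphi_{A(a)}.
$$
Its initial value plus all its increases is at most $2^k|d|w_{m-1}$. Each update of $d$ lowers it by at least $|d|/(2\Gamma_m)$. So $d$ is updated at most $w_m$ times. This proves the induction step, the rank bound and the bound on running time. ∎

#### A.1.3 A decomposition without cancellation

A tuple $(i_1,\dots,i_k)$ is *compatible* with a system if, for every $A$, the items $(r,i_r)$, $r\in A$, lie in one cell of $\mathcal P_A$. Denote the matrices of that cell by $H_A,G_A^+,G_A,\Pi_A$. A compatible tuple is *resolved* if
$$
\operatorname{tr}(\Pi_AG_E\Pi_{A'}G_E)\le\theta^2,\qquad E=A\cup A', \tag{A.4}
$$
whenever $A$ and $A'$ are incomparable under inclusion.

**Lemma 3.** For a resolved tuple, every $v=\sum_r\gamma_rx_{i_r}$ can be written as $v=\sum_Av_A$, with $v_A\in\operatorname{range}\Pi_A$ and
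$$
\sum_A\|v_A\|^2\le2\|v\|^2+2\|\gamma\|^2/T.
$$

*Proof.* For $A=\{r\}$, choose $\Theta_A$ proportional to $x_{i_r}$ with $H_A\Theta_A=\gamma_rx_{i_r}$. In increasing order of set size, define
$$
\Theta_E=\sum_{A\subsetneq E}v_A\quad(|E|\ge2),\qquad v_A=(G_A^+)^{-1}H_A\Theta_A.
$$
Summing $G_A^+v_A=H_A\Theta_A$ over $A$ gives
$$
\sum_Av_A+\sum_{|E|\ge2}H_E\Theta_E=v+\sum_{|E|\ge2}H_E\Theta_E.
$$
Thus $v=\sum_Av_A$.

Put $e_A=v_A'G_A^+v_A\ge\|v_A\|^2$ and $h_A=\Theta_A'H_A\Theta_A$. Note that $h_{\{r\}}\le\gamma_r^2/T$. Expanding the quadratic forms gives
$$
\|v\|^2+\sum_{|E|\ge2}h_E=\sum_{A,A'}v_A'\Big(I+\sum_{E\supsetneq A,\ E\supsetneq A'}H_E\Big)v_{A'}.
$$
The terms on the right are of three kinds.

- The diagonal terms equal $e_A$.
- For fixed $A'$, the terms with $A\subsetneq A'$ sum to $\Theta_{A'}'G_{A'}^+v_{A'}=h_{A'}$. The transposed terms contribute the same amount.
- For an incomparable pair, the matrix in parentheses is $G_{A\cup A'}$.

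Rearranging, and adding $\sum_rh_{\{r\}}$ to both sides,
$$
\|v\|^2+\sum_rh_{\{r\}}=\sum_A(e_A+h_A)+\sum_{A,A'\text{ incomparable}}v_A'G_{A\cup A'}v_{A'}. \tag{A.5}
$$

To bound the last sum, write $H_A=RR'$, $\chi=R'\Theta_A$ and $\Lambda=I+R'(G_A^+)^{-1}R$. Then $v_A=(G_A^+)^{-1}R\chi$ and $e_A+h_A=\chi'\Lambda\chi$. The Woodbury identity gives $\Pi_A=(G_A^+)^{-1}R\Lambda^{-1}R'(G_A^+)^{-1}$. Since $\chi\chi'\preceq(\chi'\Lambda\chi)\Lambda^{-1}$,
$$
v_Av_A'\preceq(e_A+h_A)\Pi_A.
$$
In particular $v_A\in\operatorname{range}\Pi_A$. Together with (A.4), this yields
$$
|v_A'G_{A\cup A'}v_{A'}|\le\theta\sqrt{(e_A+h_A)(e_{A'}+h_{A'})}.
$$
The last sum in (A.5) is therefore at most $2^k\theta\sum_A(e_A+h_A)=\frac12\sum_A(e_A+h_A)$ in absolute value. The lemma follows. ∎

### A.2 Proof of Theorem 3

We construct a small tree of systems such that every tuple is resolved at some node. At the root, $\mathcal P_E=\{\Omega_E\}$ for $|E|\ge2$, so every tuple is compatible. At each node, Lemma 2 is applied afresh.

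*Clusters at a node.* Fix incomparable $A,A'$, and let $E=A\cup A'$, $m=|E|$ and $d\in\mathcal P_E$. Map an item $a=(r,i)\in d$ to the cell $A(a)$ if $r\in A$, and to $A'(a)$ otherwise. Let $V$ be the image of this map, and let $\omega$ be the image of the uniform distribution on $d$.

For $c\in V$, put $Y_c=G_d^{1/2}\Pi_cG_d^{1/2}$. By (A.2) and Lemma 2,
$$
0\preceq Y_c\preceq I,\qquad \operatorname{rank}Y_c\le w_{m-1},\qquad \sum_c\omega(c)Y_c\preceq\frac{2}{\Gamma_m}I.
$$
Hence $\kappa(c,c')=\operatorname{tr}(Y_cY_{c'})$ satisfies the hypotheses of Lemma 1 with $w=w_{m-1}$. Each vertex receives, for each level $L$, an ordered list of the at most $e^{2\tau L}$ clusters of that level that contain it.

*Moves.* A move is a choice of $(A,A',L,s,s')$, with $L\ge L_0$ and $1\le s,s'\le e^{2\tau L}$. Here $L_0$ is the value for $w=w_{m-1}$. The move acts as follows in every $d\in\mathcal P_E$.

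1. Each vertex from $\mathcal P_A$ takes the cluster in place $s$ of its level $L$ list. Each vertex from $\mathcal P_{A'}$ takes the cluster in place $s'$.
2. The cell $d$ is split by grouping items whose vertices took the same cluster. Items whose list is too short form cells of their own.
3. Each $\mathcal P_{E'}$ with $E'\subsetneq E$ is refined by intersection with the new $\mathcal P_E$.

The result is again a system. The tree contains all sequences of moves with $\sum L\le2^k\log(kn)$.

*Every tuple is resolved at some node.* Suppose that a compatible tuple violates (A.4) for $A,A'$. Its items with positions in $A$ map to one vertex $c$, and those with positions in $E\setminus A$ map to another vertex $c'$. Since $\kappa(c,c')>\theta^2$, some cluster, of level $L$ say, contains both.

Choose $s$ and $s'$ to point to this cluster. After this move the tuple is still compatible, and its cell in $\mathcal P_E$ has shrunk by a factor of at least $e^L$. The tuple has fewer than $2^k$ cells. Their sizes lie between $1$ and $kn$ and never increase. Repeating such moves therefore stays within the tree, and ends at a node where the tuple is resolved.

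*The tree is small.* There are at most $4^ke^{4\tau L}\le e^{5\tau L}$ moves of level $L$. The sum of $e^{-\tau L}$ over all admissible levels is at most $1/2$. Weighting each sequence of moves by $\exp(-6\tau\sum L)$ shows that the number of nodes is at most
$$
\exp\{6\tau2^k\log(kn)\}\sum_{i\ge0}2^{-i}=2kn.
$$

*The blocks.* Take the range of $\Pi_c$ for every cell $c$ at every node, and project it on the column space of $X$. These subspaces form $\mathcal U$. There are at most $C_kn^2$ of them, each has dimension at most $w_k\le K$, and they are computed in polynomial time.

Given $\gamma$, choose a tuple containing its support and a node where that tuple is resolved. Project the decomposition of Lemma 3 on the column space. This writes $X\gamma$ as a sum of fewer than $2^k$ vectors, each in a block. By the Cauchy–Schwarz inequality, their norms sum to at most $2^k(\|X\gamma\|+T^{-1/2}\|\gamma\|)$. Inequality (4) follows. ∎

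### A.3 Auxiliary lemmas for the score routine

In this section Assumptions 1–3 hold, so $K$, $\log N$ and $1/\varepsilon$ are all $T^{o(1)}$. The set $\mathcal T_1$ is deterministic, with $|\mathcal T_1|\ge T/\log T$. The trial value $b$ may depend on observations outside $\mathcal T_1$ and on independent randomisation. Write
$$
\Delta=\beta_j-b,\qquad s_z^2=\sum_tz_t^2\operatorname{Var}(u_t\mid X)\le\sigma^2.
$$

We use the following standard bound, obtained from a net of the unit sphere of $U$. If $\chi$ has independent centred entries with sub-Gaussian norm at most $h$, and $U$ is a fixed subspace with $\dim U\le K+1$, then
$$
\Pr\big(\|P_U\chi\|>Ch\sqrt{K+\log N}\big)\le N^{-10}. \tag{A.6}
$$

**Lemma 4.** Condition on $X$ and $b$, with $\max_{i,t}|x_{it}|\le B$ and $|b|\le2B$. For large $T$, with probability at least $1-N^{-5}$,
$$
Z=\Delta D+z'u+R_1,\qquad W=s_z+\varepsilon+R_2,\qquad |R_1|+|R_2|\le T^{-1/8}+|\Delta|T^{\delta/3}.
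$$
Moreover, conditionally on the $J$ boosting stages, $z$ is fixed and the errors $u_t$, $t\in\mathcal T$, keep their original joint distribution given $X$.

*Proof.* The last statement holds because the stages use errors only from the rows in $I_1,\dots,I_J$. Put $v_0=\sum_{i\ne j}\beta_ix_i$ and $\mu=v_0+\Delta x_j$, so that $y^b=\mu+u$ and $|\mu_t|\le3B^2$.

*Step 1: sampling error.* Given the earlier stages, $\tilde y_l-\mu^{\mathcal T_l}$ has independent centred entries with sub-Gaussian norm $O(B^2/\rho)$. Apply (A.6) to each space $\operatorname{span}(f_l)\oplus U$, with $U\in\mathcal U(\mathcal T_l,f_l)$ and $l\le J$. With probability at least $1-N^{-6}$, all these projections of $\tilde y_l-\mu^{\mathcal T_l}$ have norm at most a number $a=T^{o(1)}/\rho$. We work on this event.

*Step 2: boosting.* Put
$$
e_l=\|\mu^{\mathcal T_l}-f_l\|,\qquad r=M_{f_l}\mu^{\mathcal T_l},\qquad v=M_{f_l}v_0^{\mathcal T_l},
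$$
$$
d=|\Delta|\|x_j\|+1,\qquad e_*=2d+2^{k+5}a.
$$
Then $\|r\|\le e_l$ and $\|r-v\|\le d-1$. By orthogonality,
$$
e_{l+1}^2\le\|r\|^2-\|P_{\widehat U}r\|^2+a^2.
$$
If $\|r\|<e_*$, this gives $e_{l+1}\le2e_*$.

If $\|r\|\ge e_*$, then $r'v\ge\|r\|^2/2$ and $\|v\|+1\le2\|r\|$. The vector $v$ is a $k$ sparse combination of the columns that define the blocks, and its coefficient vector has norm at most $B\le\sqrt T$. Inequality (4) with $z=r$ therefore gives $\max_U\|P_Ur\|\ge2^{-k-2}\|r\|$. Blocks are orthogonal to $f_l$, so $P_U\mu^{\mathcal T_l}=P_Ur$. The selected block thus satisfies
$$
\|P_{\widehat U}r\|\ge2^{-k-2}\|r\|-2a\ge2^{-k-3}\|r\|.
$$
Hence $e_{l+1}^2\le(1-4^{-k-4})e_l^2$.

Since $e_1\le3B^2\sqrt T$ and $J\ge(\log T)^2$, the two cases together yield
$$
\|\mu^{\mathcal T}-f\|\le2e_*\le T^{o(1)}\big(T^{\delta/4}+|\Delta|\sqrt T\big). \tag{A.7}
$$

*Step 3: the numerator.* Since $z=z^{\mathcal T}$ and $z'f=0$, we have $R_1=z'v_0=z'M_fv_0^{\mathcal T}$. By (4), the constraints in (2), and (A.7),
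$$
|R_1|\le2^k\eta(2e_*+d)\le T^{o(1)}\big(T^{-1/4}+|\Delta|T^{\delta/4}\big).
$$

*Step 4: the scale.* The norms $\|z\circ(y^b-f)\|$ and $\|z\circ u\|$ differ by at most $\eta\|\mu^{\mathcal T}-f\|$, which obeys the same bound as $R_1$. We have $\sum_tz_t^4\le\eta^2$ and $\max_tz_t^2\le\eta^2$. Bernstein's inequality therefore gives
$$
\big|\|z\circ u\|^2-s_z^2\big|\le C\eta\log N
$$
with probability at least $1-N^{-10}$. Since $\eta\le T^{-3/8}$, it follows that $\big|\|z\circ u\|-s_z\big|\le T^{-3/16+o(1)}$. Adding these bounds proves the lemma. ∎

**Lemma 5.** Under Assumption 4$(j)$, $D\ge\{1-o_p(1)\}\nu_j\sqrt{|\mathcal T_1|}$.

*Proof.* Condition on $\bar x_j$, $(x_i)_{i\ne j}$, all the $\xi_t$, all random row draws, and the entries of $\zeta_j$ outside $\mathcal T$. By Assumption 2, this fixes $b$, $\mathcal T$, $f$ and $\mathcal U(\mathcal T,f)$. The entries of $\zeta=\zeta_j^{\mathcal T}$ in $\mathcal T$ keep their original joint distribution. Since $J\rho\to0$, we also have $|\mathcal T|/|\mathcal T_1|\to_p1$.

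Let $\tilde\zeta$ be the residual from projecting $\zeta$ on $\operatorname{span}(f,\bar x_j^{\mathcal T})$. This span has dimension at most two. Hence $\|\zeta-\tilde\zeta\|=O_p(1)$ and $\|\tilde\zeta\|=\{1+o_p(1)\}\sqrt{|\mathcal T_1|}$.

Apply (A.6) to the blocks and to the coordinate axes. With probability tending to one, $\|\tilde\zeta\|_\infty$ and $\max_U\|P_U\tilde\zeta\|$ are at most $T^{o(1)}$. The vector $z_0=\tilde\zeta/\|\tilde\zeta\|$ is then feasible in (2). Since $z_0'\bar x_j=0$, its objective value is $\nu_j\|\tilde\zeta\|$.

Finally, the optimisation error $\|x_j\|/T$ is at most one with probability tending to one, while $\nu_j\sqrt{|\mathcal T_1|}\to\infty$. ∎

### A.4 Proofs of Theorems 1 and 2

By Assumption 1, we may restrict attention to the event $\max_{i,t}|x_{it}|\le B$.

**Proof of Theorem 1.** (a) If $j\notin S$, then $\Delta=0$. On the event of Lemma 4, and for large $T$, selection of $j$ implies
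$$
|z'u|>q_n(s_z+\varepsilon/2).
$$
Condition on $X$ and the boosting stages, and put $h=q_n/(s_z+\varepsilon/2)\le T^{o(1)}$. Since $\|z\|_\infty\le\eta$ and $h\eta\to0$, Assumption 2 gives
$$
\log E\exp(\pm hz'u)\le h^2s_z^2/2+Ch^3\eta=h^2s_z^2/2+o(1).
$$
Moreover, $s_z\le\sigma$ implies $s_z^2/(s_z+\varepsilon/2)^2\le1-\varepsilon/(2\sigma+1)$. By Chernoff's bound,
$$
\Pr(j\in\widehat S\mid X)\le N^{-5}+3\exp\Big\{-\frac{q_n^2}{2}\Big(1+\frac{\varepsilon}{2\sigma+1}\Big)\Big\}.
$$
Now $q_n^2=2\log n-O(\log\log n)$ and $\varepsilon\log n=(\log n)^{3/4}$. The right side is therefore $o(1/n)$, and a union bound proves (a).

(b) For $j\in S$ we have $\Delta=\beta_j$ and $z'u=O_p(1)$. Also $(1+q_n)T^{\delta/3}=o(\nu_j\sqrt T)$. Lemmas 4 and 5 give
$$
|Z_j|-q_nW_j\ge\{1-o_p(1)\}\nu_j\sqrt T|\beta_j|-\{1+o(1)\}q_n\sigma-O_p(1).
$$
By (3), this is positive with probability tending to one. There are at most $k$ signals, so (b) follows from (a).

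(c) The routine is called $n$ times. Each call applies Theorem 3 a total of $J+1$ times and solves (2) once. Within the subspace defined by its equality constraints, the feasible set of (2) lies between the balls of radii $\eta$ and $1$. It has polynomially many constraints, so the ellipsoid method reaches the required accuracy in polynomial time. ∎

**Proof of Theorem 2.** (a) The whole line always covers $\beta_j$, so suppose that $D_0\ge T^{3\delta/4}$ and $D>0$. Lemma 4 for the first run shows that, with probability tending to one,
$$
|\tilde b-\beta_j|\le\frac{\log T+BT^{\delta/3}}{D_0}\le T^{-5\delta/12+o(1)}.
$$
In particular $|\tilde b|\le2B$. Lemma 4 then applies to the second run, with
$$
|R_1|+|R_2|\le T^{-1/8}+T^{-\delta/12+o(1)}=o(\varepsilon).
$$
The interval misses $\beta_j$ only if $|Z-\Delta D|>qW$. For large $T$ this implies $|z'u|>q(s_z+\varepsilon/2)$.

If $s_z\le\varepsilon^2$, Chebyshev's inequality bounds the conditional probability of this event by $4\varepsilon^2/q^2=o(1)$. If $s_z>\varepsilon^2$, the Berry–Esseen theorem bounds it by $\alpha+C\eta/\varepsilon^6=\alpha+o(1)$.

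(b) Lemma 5 gives $D_0\ge\{1-o_p(1)\}T^\delta/\sqrt{\log T}$. The second run therefore takes place with probability tending to one. In that run, $W\le\sigma+o_p(1)$ by the proof of (a), and $D\ge\{1-o_p(1)\}\nu_j\sqrt T$ by Lemma 5. The length of the interval is $2qW/D$, which gives the stated bound.

(c) The routine is called at most twice, so the proof of Theorem 1(c) applies. ∎
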